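\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{exa}{Example}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathscr K}
\newcommand{\Cp}{\operatorname{Cap}}

\title{Principal Eigenvalues without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}\quad
This paper studies the decay rate of Markov processes which need be neither symmetric nor one-dimensional. For every irreducible Markov process, we prove that the principal eigenvalue satisfies $(4\delta)^{-1}\le\lambda_0\le\delta^{-1}$. Here $\delta$ is the largest mean, along a cycle of sets, of the expected time spent in a set when starting from the preceding one. The factor $4$ is best possible. For diffusions in dimension one $\delta$ is exactly Muckenhoupt's constant, and for reversible chains the lower estimate implies Maz'ya's. In general, cycles of bounded length do not suffice. We also obtain a characterization of the Hardy weights of non-symmetric elliptic operators, a converse to Khas'minskii's lemma, an approximating procedure with a universal error, and criteria for exponential ergodicity.

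\medskip
\noindent{\bf Keywords}\quad Principal eigenvalue, non-symmetric Markov process, Green operator, basic estimates, positivity criterion, exponential ergodicity

\noindent{\bf MSC}\quad 60J25, 60J45, 35P15

\section{Introduction}

The starting point of this paper is the basic estimate of Chen, Wang and Zhang \cite[Theorem 2]{CWZ}. For a diffusion on $(0,D)$ with speed measure $\mu$ and scale measure $\nu$, reflected at $0$ and killed at $D$, it reads
\begin{equation}\label{basic}
(4\delta)^{-1}\le\lambda_0\le\delta^{-1},\qquad \delta=\sup_{x\in(0,D)}\mu(0,x)\,\nu(x,D).
\end{equation}
The constant $\delta$ goes back to Kac and Krein \cite{KK} and Muckenhoupt \cite{Mu}. The estimate has two merits: the test objects are sets rather than functions, and the factor is universal. In higher dimensions it remains true with Maz'ya's constant $\sup_A\mu(A)/\Cp(A)$. See \cite{Ma}, and \cite{FU,C05} for general symmetric Dirichlet forms. Hermon \cite[Theorem 2]{He} gave a related estimate for reversible chains in terms of mean exit times from sets. All these results rest on symmetry. It comes for free for a diffusion on an interval, but a typical drift in the plane destroys it.

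Without symmetry, much less is known. There are exact variational formulas for $\lambda_0$ (cf.\ \cite{DV,BNV,Pi}), but they run over all positive functions. Khas'minskii's lemma \cite{Kh} bounds $\lambda_0$ from below by the reciprocal of the largest mean lifetime, and symmetrization with respect to a given invariant measure yields another lower bound. Either bound may vanish while $\lambda_0>0$. Two-sided results for non-reversible processes, such as \cite[Theorem 3]{He} and \cite{EL}, concern $L^2$-relaxation times. These are governed by singular values and not by the principal eigenvalue. We know of no earlier analogue of \eqref{basic} for general non-symmetric processes.

The difficulty is easy to describe. A process may travel for a long time and then come back with a very small probability. Its decay rate can then be small although no single set holds it for long. We therefore test with cycles of sets $A_1\to A_2\to\cdots\to A_m\to A_1$. Let $\tau(A,B)$ be the least expected time spent in $B$ by the process started in $A$. In its simplest form, our result says that
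$$
\kappa\le\lambda_0^{-1}\le7\kappa,\qquad
\kappa=\sup_{\text{cycles}}\big[\tau(A_1,A_2)\,\tau(A_2,A_3)\cdots\tau(A_m,A_1)\big]^{1/m},
$$
for every irreducible Markov process. If the geometric mean is replaced by a slightly larger one, then $7$ becomes $4$, and we recover \eqref{basic} exactly, with the same $\delta$.

The paper is arranged as follows. Section 2 states the criterion and the basic estimates, a dual formula, an approximating procedure, and an estimate for exponential moments. They are proved in Section 3. The key step writes $G^m\one_B(x)$, where $G$ is the Green operator, as the volume of a subset of $\mathbb R_+^m$. The cycles confine this subset to a region of controlled volume. Section 4 returns to the symmetric case and gives examples on the optimality of the criterion. Section 5 treats ergodic chains. For monotone chains with arbitrary jumps in both directions, the criterion there involves points only.

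Two ingredients are borrowed. Lemma \ref{mp}\,(2) below is a variant of the exponential lower bound of Grigor'yan and Verbitsky \cite[Theorem 1.1]{GV}, and its proof follows their iteration. Maximal cycle means and their dual description are standard in max-plus spectral theory \cite{AGW}, where the nodes are the states. Here the nodes are sets of states, and this is what makes the constants universal.

\section{The general case}

Let $(E,\mathscr E)$ be a measurable space, and let $G$ be a kernel on it which is a countable sum of finite kernels. Functions are measurable with values in $[0,\infty]$. We use the conventions $0\cdot\infty=0$ and $1/0=\infty$. The main example is the Green operator
\begin{equation}\label{green}
Gf(x)=\EE_x\int_0^\zeta V(X_t)f(X_t)\,\dd t
\end{equation}
of a time-homogeneous, progressively measurable Markov process $X$ with lifetime $\zeta$. The weight $V\ge0$ is finite, and $V=1$ unless otherwise stated. We need two hypotheses.

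\begin{itemize}
\item[(H1)] (Maximum principle) If $s\in[0,\infty)$ and $Gf\le s$ on $\{f>0\}$, then $Gf\le s$ on $E$.
\item[(H2)] (Irreducibility) There are a measure $\mu$, sets $E_j\uparrow E$ with $0<\mu(E_j)<\infty$, and numbers $\varepsilon_j>0$ such that
$$G(x,A)\ge\varepsilon_j\,\mu(A\cap E_j),\qquad x\in E_j,\ A\in\mathscr E.$$
Besides, $G(\cdot,A)=0$ $\mu$-a.e.\ whenever $\mu(A)=0$.
\end{itemize}

By Lemma \ref{hyp} below, \eqref{green} always satisfies (H1), and every irreducible process on a countably generated space satisfies (H2). For an irreducible chain on a countable set, one takes finite sets $E_j$.

Call $f$ a \emph{$\lambda$-supersolution} if $f>0$, $f\not\equiv\infty$ and $\lambda Gf\le f$. The principal eigenvalue is
\begin{equation}\label{lam}
\lambda_0=\sup\{\lambda\ge0:\ \text{there is a $\lambda$-supersolution}\}.
\end{equation}
This is the double integral form of \cite[Theorem 1]{CWZ}, whose operator $I\!I(f)$ is $Gf/f$. For Markov processes, $\lambda_0$ is the usual decay rate (Lemma \ref{rad}).

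To state the results, let $\KK$ be the class of sets $A\in\mathscr E$ with $\mu(A)>0$ which are contained in some $E_j$. For nonempty sets $A$ and $B$, define
$$\tau(A,B)=\inf_{x\in A}G(x,B).$$
By (H2), $\tau(A,B)>0$ for $A,B\in\KK$. A \emph{cycle} is a sequence $A_1,\dots,A_m\in\KK$, $m\ge1$, with the convention $A_{m+1}=A_1$. We write $\tau_i=\tau(A_i,A_{i+1})$. Next, set
$$F(t)=t\quad(0\le t\le1),\qquad F(t)=e^{t-1}\quad(t\ge1).$$
For positive $t_1,\dots,t_m$, let $M(t_1,\dots,t_m)$ be the unique $c>0$ such that $\prod_iF(t_i/c)=1$. It is infinite if some $t_i$ is. Since $t\le F(t)\le e^{t-1}$, the mean $M$ lies between the geometric and the arithmetic means. Finally, define
\begin{equation}\label{del}
\delta=\sup_{\text{cycles}}M(\tau_1,\dots,\tau_m),\qquad
\kappa=\sup_{\text{cycles}}(\tau_1\cdots\tau_m)^{1/m}.
\end{equation}

\begin{thm}[Criterion and basic estimates]\label{main}
Let {\rm(H1)} and {\rm(H2)} hold. Then $\lambda_0>0$ iff $\delta<\infty$, and iff $\kappa<\infty$. More precisely,
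$$(4\delta)^{-1}\le\lambda_0\le\delta^{-1},\qquad (7\kappa)^{-1}\le\lambda_0\le\kappa^{-1}.$$
Both bounds in terms of $\delta$ can be attained.
\end{thm}

Thus each cycle gives an upper bound of $\lambda_0$. Dually, by the next result, each positive set function gives a lower bound. It is not required to be monotone or subadditive.

\begin{pro}[Dual formula]\label{dual}
Let {\rm(H2)} hold and $c\in(0,\infty)$. Then $\delta\le c$ iff there is $\phi:\KK\to(0,\infty)$ such that
$$F\big(\tau(A,B)/c\big)\le\phi(B)/\phi(A),\qquad A,B\in\KK.$$
The same holds for $\kappa$, with $F$ replaced by the identity.
\end{pro}

Our first application is to elliptic operators. Let $\Omega\subset\mathbb R^d$ be an arbitrary domain, and let
$$L=\sum_{i,k}a_{ik}(x)\partial_i\partial_k+\sum_ib_i(x)\partial_i-c(x).$$
Assume that $(a_{ik})$ is positive definite at each point, $c\ge0$, $V>0$, and all these functions are locally H\"older continuous. Let $g$ be the minimal Green function of $L$ in $\Omega$, possibly identically infinite.

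\begin{cor}[Hardy weights]\label{ell}
The constant
$$\lambda_0(L,V)=\sup\{\lambda:\ Lu+\lambda Vu\le0\text{ for some positive }u\in C^2(\Omega)\}$$
satisfies the estimates of Theorem \ref{main}, where $\KK$ consists of the relatively compact Borel subsets of $\Omega$ of positive Lebesgue measure and
$$\tau(A,B)=\inf_{x\in A}\int_Bg(x,y)V(y)\,\dd y.$$
\end{cor}

Note that the factors $4$ and $7$ do not depend on the dimension, the domain, the ellipticity or the drift. For symmetric operators, Hardy weights are characterized by capacity; see \cite{Ma,DP}.

The basic estimates can be improved by using powers of $G$, in the spirit of \cite[Theorem 3]{CWZ}. For $n\ge2$, set $F_n(t)=\max\{t,4^{-n}t^2\}$ and $\tau^{(n)}(A,B)=\inf_{x\in A}G^n(x,B)$.

\begin{thm}[Approximating procedure]\label{app}
Let {\rm(H1)} and {\rm(H2)} hold. For $n\ge2$, define
$$\delta_n=\inf\Big\{c>0:\ \prod_iF_n\big(c^{-n}\tau^{(n)}(A_i,A_{i+1})\big)\le1\text{ for every cycle}\Big\}.$$
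Then $(4n+4)^{-1/n}\,\delta_n^{-1}\le\lambda_0\le\delta_n^{-1}$.
\end{thm}

If cycles are replaced by paths, irreducibility can be dropped and the estimate becomes pointwise. Let $G$ be given by \eqref{green}, and put $\xi=\int_0^\zeta V(X_t)\,\dd t$. For $\lambda>0$, define
$$W_\lambda(x)=\sup\prod_{i=1}^mF\big(\lambda\tau(A_{i-1},A_i)\big).$$
The supremum is over $m\ge1$ and nonempty $A_1,\dots,A_{m-1}\in\mathscr E$, with $A_0=\{x\}$ and $A_m=E$.

\begin{thm}[Exponential moments]\label{mom}
For every Markov process as in \eqref{green}, every $x\in E$, $\lambda>0$ and $\theta\in(0,1)$, we have
$$W_\lambda(x)\le\EE_xe^{\lambda\xi},\qquad
\EE_xe^{\theta\lambda\xi/4}\le1+\frac{\theta}{1-\theta}\sqrt{W_\lambda(x)}.$$
\end{thm}

So $\xi$ has an exponential moment under $\mathbb P_x$ iff $W_\lambda(x)<\infty$ for some $\lambda>0$. Like Khas'minskii's condition $\sup_x\EE_x\xi<\infty$, this uses first moments only, but it is necessary as well as sufficient. Time-dependent potentials are covered by passing to the space-time process. For the symmetric class of quasi-metric kernels, more explicit two-sided bounds are given in \cite{FNV}.

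\section{Proofs of the results in Section 2}

We prepare five lemmas. The first two are standard in substance. They verify the hypotheses and identify $\lambda_0$. A process is called irreducible if there is a nonzero measure $\psi$ such that $G(\cdot,A)>0$ on $E$ whenever $\psi(A)>0$.

\begin{lem}\label{hyp}
The kernel \eqref{green} satisfies {\rm(H1)}. If $V=1$, the process is irreducible and $\mathscr E$ is countably generated, then it satisfies {\rm(H2)}.
\end{lem}

\begin{proof}
(a) Suppose that $Gf\le s$ on $B=\{f>0\}$. Extend all functions by zero at the cemetery, and let $\ell_t=\int_0^t\one_B(X_r)\,\dd r$. For $\alpha>0$ we have $1-e^{-\alpha\ell_t}=\int_0^t\alpha\one_B(X_r)e^{-\alpha\ell_r}\dd r$. By Tonelli's theorem and the Markov property,
$$\EE_x\int_0^\infty(Vf)(X_t)\big(1-e^{-\alpha\ell_t}\big)\dd t
=\EE_x\int_0^\infty\alpha\one_B(X_r)e^{-\alpha\ell_r}Gf(X_r)\,\dd r\le s.$$
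The set $\{t:X_t\in B,\ \ell_t=0\}$ is Lebesgue-null. Hence the left-hand side increases to $Gf(x)$ as $\alpha\to\infty$.

(b) Let $U=\int_0^\infty e^{-t}P_t\,\dd t$, where $P_t$ is the semigroup. Then $G=\sum_{k\ge1}U^k$. By the minorization theorem for irreducible kernels \cite[Theorem 2.1]{Nu}, there are $k\ge1$, a function $s_0$ with $Gs_0>0$ on $E$, and a nonzero finite measure $\nu_0$ such that $U^k(x,\cdot)\ge s_0(x)\nu_0$. Set $s=\sum_{i\ge1}2^{-i}U^is_0>0$ and $\mu=\sum_{l\ge1}2^{-l}\nu_0U^l$. Then
$$G(x,\cdot)\ge\sum_{i,l\ge1}2^{-i-l}U^{i+k+l}(x,\cdot)\ge s(x)\mu,\qquad \mu U\le2\mu.$$
So (H2) holds with $E_j=\{s>1/j\}$, starting from a large $j$.
\end{proof}

\begin{lem}\label{rad}
Let {\rm(H2)} hold.

$(1)$ If $\lambda>0$ and $f$ is a $\lambda$-supersolution, then $0<\inf_Af<\infty$ for all $A\in\KK$.

$(2)$ Let $B=E_1$ and $a_m=\mu(\one_BG^m\one_B)$. Then $\lambda_0^{-1}=\limsup_ma_{nm}^{1/(nm)}$ for every $n\ge1$.
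\end{lem}

\begin{proof}
For $x\in E_j$, we have $f(x)\ge\lambda\varepsilon_j\mu(f\one_{E_j})>0$. Since $f$ is finite at some point, it follows also that $\mu(f\one_{E_j})<\infty$ for all $j$. This proves (1).

Moreover $G^m\one_B\le\lambda^{-m}f/\inf_Bf$, so $\limsup_ma_m^{1/m}\le\lambda^{-1}$. Conversely, if $\lambda>0$ and $\sum_m\lambda^ma_m<\infty$, then $\sum_{m\ge0}\lambda^mG^m\one_B$ is a $\lambda$-supersolution. This proves (2) for $n=1$. The general case follows because $a_{m+1}\ge\varepsilon_1\mu(B)a_m$.
\end{proof}

For a process with $V=1$, we have $\sum_{m\ge0}\lambda^mG^{m+1}=\int_0^\infty e^{\lambda t}P_t\,\dd t$. Thus $\lambda_0$ is the abscissa of convergence of $\int_0^\infty e^{\lambda t}\mu(\one_BP_t\one_B)\,\dd t$. For chains, it is the decay parameter of Kingman \cite{Ki}.

The next two lemmas are the core of the paper. They use neither symmetry nor the maximum principle.

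\begin{lem}[Volume formula]\label{vol}
Let $K$ be a countable sum of finite kernels, and let $B\in\mathscr E$. For $\mathbf t=(t_1,\dots,t_m)\in(0,\infty)^m$, define
$$A_0=B,\qquad A_k=A_k(t_1,\dots,t_k)=\{x:K(x,A_{k-1})>t_k\},\quad1\le k\le m.$$
Then
$$K^m\one_B(x)=\int_{(0,\infty)^m}\one_{A_m(\mathbf t)}(x)\,\dd\mathbf t,\qquad x\in E.$$
\end{lem}

\begin{proof}
By induction, $\one_{A_k}(x)$ is jointly measurable in $(x,t_1,\dots,t_k)$. We have
$$K\one_{A_{k-1}}(x)=\int_0^\infty\one_{A_k}(x)\,\dd t_k.$$
With $k=1$ this is the formula for $m=1$. Applying $K$ to the formula for $m-1$ and using Tonelli's theorem, we obtain the formula for $m$.
\end{proof}

\begin{lem}\label{key}
Let $K$ be a countable sum of finite kernels satisfying {\rm(H2)}, and write $\tau_K(A,A')=\inf_{x\in A}K(x,A')$. Let $\Psi$ be a nondecreasing function with $\Psi(t)\ge t/c$ for some $c\in(0,\infty)$. Suppose that
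$$\prod_i\Psi\big(\tau_K(A_i,A_{i+1})\big)\le1\qquad\text{for every cycle}.$$
Then, with $B=E_1$, we have for $\theta\in(0,1)$ and $m\ge1$ that
$$\mu(\one_BK^m\one_B)\le\mu(B)^{1-\theta}\Big(\frac c{\varepsilon_1}\Big)^\theta\bigg(\int_0^\infty\Psi(t)^{-\theta}\,\dd t\bigg)^m.$$
\end{lem}

\begin{proof}
Fix $j$, and apply Lemma \ref{vol} to $K_j(x,\cdot)=\one_{E_j}(x)K(x,\cdot)$. All the sets $A_k$ then lie in $E_j$, and
\begin{equation}\label{int}
\mu(\one_BK_j^m\one_B)=\int_{(0,\infty)^m}v(\mathbf t)\,\dd\mathbf t,\qquad v(\mathbf t):=\mu\big(B\cap A_m(\mathbf t)\big).
\end{equation}
Suppose that $v(\mathbf t)>0$. Since $K(\cdot,A_{k-1})>0$ on $A_k$, the last condition in (H2) shows successively that $A_m,\dots,A_1$ have positive measure. Hence
$$B\to A_m\to A_{m-1}\to\cdots\to A_1\to A_0=B$$
is a cycle. By (H2), $\tau_K(B,A_m)\ge\varepsilon_1v(\mathbf t)$. By construction, $\tau_K(A_k,A_{k-1})\ge t_k$. The assumption therefore gives
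$$c^{-1}\varepsilon_1v(\mathbf t)\prod_{k=1}^m\Psi(t_k)\le1.$$
Since also $v\le\mu(B)$, we obtain for every $\mathbf t$ that
$$v(\mathbf t)\le\mu(B)^{1-\theta}v(\mathbf t)^\theta\le\mu(B)^{1-\theta}\Big(\frac c{\varepsilon_1}\Big)^\theta\prod_{k=1}^m\Psi(t_k)^{-\theta}.$$
Insert this into \eqref{int} and let $j\to\infty$, noting that $K_j^m\one_B\uparrow K^m\one_B$.
\end{proof}

The last lemma collects what is needed from the maximum principle.

\begin{lem}\label{mp}
Let {\rm(H1)} hold. Let $B\in\mathscr E$, $u=G\one_B$, $\lambda>0$, and let $f$ satisfy $\lambda Gf\le f$.

$(1)$ For $s\in[0,\infty)$, we have $G\one_{B\cap\{u>s\}}\ge u-s$.

$(2)$ If $f\ge1$ on $B$, then $f\ge F(\lambda u)$ on $E$.

$(3)$ If $f>0$, then $\lambda G\sqrt f\le2\sqrt f$.
\end{lem}

\begin{proof}
(a) The function $G\one_{B\cap\{u\le s\}}$ is at most $u$, hence at most $s$ on $B\cap\{u\le s\}$. By (H1) it is at most $s$ everywhere. This proves (1). For the other parts, replace $G$ by $\lambda G$, so that $\lambda=1$.

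(b) Let $\psi\ge1$ be continuous and nondecreasing. Write $\psi(u)=\psi(0)+\int_0^\infty\one_{\{u>s\}}\dd\psi(s)$. Then (1) gives
$$G\big(\one_B\psi(u)\big)\ge\psi(0)u+\int_0^\infty(u-s)^+\,\dd\psi(s)=\int_0^u\psi(s)\,\dd s.$$
Define $H_0=0$ and $H_{k+1}(t)=\int_0^t\max\{1,H_k(s)\}\,\dd s$. If $f\ge H_k(u)$, then
$$f\ge Gf\ge G\big(\one_B\max\{1,H_k(u)\}\big)\ge H_{k+1}(u).$$
So $f\ge H_k(u)$ for all $k$. For $k\ge1$, we have $H_k(t)=t$ on $[0,1]$ and $H_k(t)=\sum_{l=0}^k(t-1)^l/l!$ on $[1,\infty)$. Thus $H_k\uparrow F$, and (2) follows.

(c) By (H1), $G(f\one_{\{f\le s\}})\le f\wedge s$. It suffices to prove (3) at a point $x$ with $f(x)<\infty$. Then $G(x,\{f=\infty\})=0$. On $\{f<\infty\}$ we have $\sqrt f=\frac12\int_0^\infty s^{-3/2}f\one_{\{f\le s\}}\dd s$. Hence
$$G\sqrt f\,(x)\le\frac12\int_0^\infty s^{-3/2}\big(f(x)\wedge s\big)\,\dd s=2\sqrt{f(x)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
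(a) \emph{The upper estimates.} Let $\lambda>0$ and let $f$ be a $\lambda$-supersolution. By Lemma \ref{rad}\,(1) and Lemma \ref{mp}\,(2), applied to $f/\inf_Bf$,
\begin{equation}\label{step}
\inf_Af\ge F\big(\lambda\tau(A,B)\big)\inf_Bf,\qquad A,B\in\KK.
\end{equation}
Multiplying along a cycle, we get $\prod_iF(\lambda\tau_i)\le1$, that is, $M(\tau_1,\dots,\tau_m)\le\lambda^{-1}$. Therefore $\kappa\le\delta\le\lambda_0^{-1}$.

(b) \emph{The lower estimate by $\delta$.} Let $\delta<\infty$. Lemma \ref{key} applies with $K=G$, $\Psi(t)=F(t/\delta)$ and $\theta=1/2$. We have
\begin{equation}\label{four}
\int_0^\infty F(t)^{-1/2}\,\dd t=\int_0^1t^{-1/2}\,\dd t+\int_1^\infty e^{-(t-1)/2}\,\dd t=4.
\end{equation}
So $a_m\le C(4\delta)^m$ with $C$ independent of $m$. By Lemma \ref{rad}\,(2), $\lambda_0^{-1}\le4\delta$.

(c) \emph{The lower estimate by $\kappa$.} Let $\kappa<\infty$. After scaling, $\kappa=1$. Then $\tau(A,B)$ is finite for all $A,B\in\KK$, since any two sets form a cycle.

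We first show that a step $A\to B$ can be subdivided. Let $t=\tau(A,B)$, $u=G\one_B$ and $k\ge2$. Put $B_0=B$ and $B_l=B\cap\{u>lt/k\}$ for $1\le l<k$. By Lemma \ref{mp}\,(1), $G\one_{B_l}\ge u-lt/k$. Hence each of the $k$ steps
$$A\to B_{k-1}\to\cdots\to B_1\to B_0$$
has $\tau\ge t/k$. In particular $\mu(B_{k-1})>0$ by (H2), so all $B_l$ belong to $\KK$. Subdividing the $i$th step of a cycle into $k_i\ge1$ steps, we obtain $\prod_i(\tau_i/k_i)^{k_i}\le1$. Thus Lemma \ref{key} applies with
$$\Psi(t)=\sup_{k\ge1}(t/k)^k\ge t.$$
For $t\ge4$, let $k$ be an integer nearest to $r=t/e>1$. Then
$$k\log(t/k)=k+k\log(r/k)\ge2k-k^2/r=r-(r-k)^2/r\ge r-1/4.$$
Consequently,
$$\int_0^\infty\Psi^{-1/2}\,\dd t\le\int_0^4t^{-1/2}\,\dd t+\int_4^\infty e^{1/8-t/(2e)}\,\dd t=4+2e^{9/8-2/e}<7.$$
As in (b), $\lambda_0^{-1}\le7$.

(d) \emph{Optimality.} If $E$ is a single point, then $\lambda_0=\delta^{-1}$. An example with $\lambda_0=(4\delta)^{-1}$ follows Proposition \ref{one} below.
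\end{proof}

\begin{proof}[Proof of Proposition \ref{dual}]
If $\phi$ exists, multiply the inequalities along a cycle. Conversely, let $\delta\le c$ and $w(A,B)=F(\tau(A,B)/c)>0$. Define
$$\phi(A)=\sup\prod_{i=1}^mw(A_{i-1},A_i)>0,$$
the supremum being over all $m\ge1$ and all paths $E_1=A_0,A_1,\dots,A_m=A$ in $\KK$. Closing a path into a cycle shows that $\phi(A)w(A,E_1)\le1$, so $\phi(A)$ is finite. Extending a path by one step shows that $\phi(B)\ge\phi(A)w(A,B)$. The proof for $\kappa$ is the same.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ell}]
Replacing $L$ by $V^{-1}L$, assume that $V=1$. Let $E_j$ be smooth bounded domains exhausting $\Omega$, with $\overline E_j\subset E_{j+1}$. We use two classical facts (cf.\ \cite[Chapter 4]{Pi}). First, $g$ is the increasing limit of the Dirichlet Green functions of the $E_j$, and it is bounded below by a positive constant on each compact subset of $\Omega\times\Omega$. Second, the principal Dirichlet eigenvalues $\lambda^{(j)}>0$ of the $E_j$ decrease to $\lambda_0(L,1)$. So the Green operator $G$ of the minimal diffusion satisfies (H1) and (H2), with $\mu$ the Lebesgue measure. It remains to identify $\lambda_0(L,1)$ with \eqref{lam}.

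If $u>0$, $\lambda\ge0$ and $Lu+\lambda u\le0$, then $\lambda Gu\le u$ by It\^o's formula. Conversely, let $f$ be a $\lambda$-supersolution with $\lambda>0$. Let $u_j$ be the positive eigenfunction of $\lambda^{(j)}$, extended by zero. By Lemma \ref{rad}\,(1), $\beta=\sup u_j/f\in(0,\infty)$. We have
$$u_j\le\lambda^{(j)}Gu_j\le\lambda^{(j)}\beta\,Gf\le(\lambda^{(j)}/\lambda)\,\beta f.$$
Hence $\lambda^{(j)}\ge\lambda$ for all $j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{app}]
Let $\lambda>0$, and let $f$ be a $\lambda$-supersolution with $f\ge1$ on $B$. Then $G^n\one_B\le\lambda^{-n}f$. By Lemma \ref{mp}\,(3), also $G^n\one_B\le G^n\sqrt f\le(2/\lambda)^n\sqrt f$. Together these say that $f\ge F_n(\lambda^nG^n\one_B)$. Arguing as for \eqref{step}, we get $\delta_n\le\lambda_0^{-1}$.

Next, let $c>\delta_n$. The kernel $G^n$ satisfies (H2) with the same $\mu$ and $E_j$. Apply Lemma \ref{key} to it, with $\Psi(t)=F_n(t/c^n)$ and $\theta=1-1/(2n)$. We have
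$$\int_0^\infty F_n^{-\theta}\,\dd t=4^{n(1-\theta)}\Big(\frac1{1-\theta}+\frac1{2\theta-1}\Big)=2\Big(2n+\frac n{n-1}\Big)\le4n+4.$$
By Lemma \ref{rad}\,(2), $\lambda_0^{-1}\le(4n+4)^{1/n}c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mom}]
The Markov property gives Kac's formula $\EE_x\xi^m=m!\,G^m1(x)$. Hence $f(x):=\EE_xe^{\lambda\xi}$ satisfies $f=1+\lambda Gf$. Applying Lemma \ref{mp}\,(2) to $f/\beta$, for finite $\beta\le\inf_Bf$, we see that \eqref{step} holds for this $f$ and all nonempty $A$ and $B\in\mathscr E$. Iterating along a path from $\{x\}$ to $E$, we obtain $f(x)\ge W_\lambda(x)$.

For the other estimate, use Lemma \ref{vol} with $K=G$ and $B=E$. If $x\in A_m(\mathbf t)$, then $\{x\},A_{m-1},\dots,A_0$ is an admissible path, and so $\prod_kF(\lambda t_k)\le W_\lambda(x)$. Therefore
$$\one_{A_m(\mathbf t)}(x)\le\sqrt{W_\lambda(x)}\,\prod_{k=1}^mF(\lambda t_k)^{-1/2}.$$
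By \eqref{four}, $G^m1(x)\le(4/\lambda)^m\sqrt{W_\lambda(x)}$ for $m\ge1$. Multiply by $(\theta\lambda/4)^m$ and sum.
\end{proof}

\section{The symmetric case and some examples}

We now compare Theorem \ref{main} with the classical results. First take the ND-case of \cite{CWZ}. Here $E=[0,D)$, the $E_j$ are compact intervals, and
$$Gf(x)=\int_x^D\nu(\dd s)\int_0^sf\,\dd\mu.$$
If $f$ is a $\lambda$-supersolution with $\lambda>0$, then so is the continuous function $Gf$. Hence \eqref{lam} is the eigenvalue of \cite{CWZ}, by Theorem 1\,(2) there.

\begin{pro}\label{one}
In the ND-case, the constants $\delta$ in \eqref{basic} and \eqref{del} coincide.
\end{pro}

\begin{proof}
Let $\varphi(x)=\nu(x,D)$ and $c=\sup_x\mu(0,x)\varphi(x)$. The cycle consisting of the single set $[0,x]$ has $\tau=\mu(0,x)\varphi(x)$. So $\delta\ge c$. Now let $c<\infty$, $A,B\in\KK$, $a=\sup A$ and $b=\sup B$. By continuity,
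$$\tau(A,B)\le\int_a^D\mu(0,s\wedge b)\,\nu(\dd s)\le
\begin{cases}c\,\varphi(a)/\varphi(b),&a\ge b,\\
c\,\big(1+\log[\varphi(a)/\varphi(b)]\big),&a<b.\end{cases}$$
In both cases $F(\tau(A,B)/c)\le\varphi(a)/\varphi(b)$. Proposition \ref{dual}, with $\phi(A)=1/\varphi(\sup A)$, gives $\delta\le c$.
\end{proof}

For $L=\dd^2/\dd x^2+\dd/\dd x$ on $[0,\infty)$, we have $\mu(\dd x)=e^x\dd x$ and $\varphi(x)=e^{-x}$, so $\delta=1$. Substituting $f=e^{-x/2}v$ turns the Rayleigh quotient into
$$\frac14+\Big(\int_0^\infty v'^2\,\dd x+\frac{v(0)^2}2\Big)\Big/\int_0^\infty v^2\,\dd x.$$
Hence $\lambda_0=1/4$, and the factor $4$ is attained.

Next, consider a transient irreducible chain on a countable set which is symmetric with respect to $\mu$. Let $\mathcal D$ be its Dirichlet form, and let $\mathscr F$ be the $\mathcal D$-completion of the finitely supported functions. For finite $A$, set $\Cp(A)=\inf\{\mathcal D(h,h):h\in\mathscr F,\ h\ge1\text{ on }A\}$. The following result shows that our lower estimate is never worse than Maz'ya's.

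\begin{pro}\label{maz}
We have $\delta\le\sup_{A\in\KK}\mu(A)/\Cp(A)$.
\end{pro}

\begin{proof}
Denote the supremum by $c$ and assume it finite. Fix $A,B\in\KK$, and put $T=\tau(A,B)$ and $u=G\one_B$. Recall that $u\in\mathscr F$, that $\mathcal D(u,h)=\mu(h\one_B)$ for $h\in\mathscr F$, and that Lipschitz functions vanishing at $0$ operate on $\mathscr F$ (cf.\ \cite[Section 1.5]{FOT}). By (H1), $T\le\max_Bu$. So $w(s):=\mu(B\cap\{u>s\})$ is bounded away from zero on $[0,T)$. For $0<t\le T$, define
$$R(t)=\int_0^t\frac{\dd s}{w(s)},\qquad\psi(r)=R(r\wedge t),\qquad\chi(r)=\int_0^{r\wedge t}\frac{\dd s}{w(s)^2}.$$
The Cauchy--Schwarz inequality gives $(\psi(r)-\psi(r'))^2\le(r-r')(\chi(r)-\chi(r'))$. Hence
$$\mathcal D(\psi(u),\psi(u))\le\mathcal D(u,\chi(u))=\mu(\chi(u)\one_B)=R(t).$$
Thus every finite subset of $\{u\ge t\}$ has capacity at most $1/R(t)$. It follows that $w(t)\le c\min\{\Cp(B),1/R(t)\}$. So $Y(s)=\Cp(B)R(cs)$ satisfies $Y(0)=0$ and $Y'\ge\max\{1,Y\}$ a.e.\ on $(0,T/c)$, whence $Y\ge F$. Since $A\subset\{u\ge T\}$,
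$$\Cp(A)\le1/R(T)\le\Cp(B)/F(T/c).$$
Apply Proposition \ref{dual} with $\phi=\Cp$.
\end{proof}

\begin{rem}
A capacitary lower bound holds for every transient irreducible chain, reversible or not. Given any measure $\omega$ with positive finite point masses, set $\Cp_\omega(A)=\sup\{\eta(A):\eta G\le\omega\}$, where $\eta$ runs over measures. If $\eta G\le\omega$, then $\eta(A)\tau(A,B)\le\omega(B)$. Taking $\phi=\omega$ in Proposition \ref{dual}, we obtain
$$\lambda_0\ge\frac17\inf_{A\in\KK}\frac{\Cp_\omega(A)}{\omega(A)}.$$
\end{rem}

The criterion runs over all sets and over cycles of all lengths, and it assumes the maximum principle. The following examples show that each of these is needed.

\begin{exa}[Points cannot replace sets]
For the simple random walk on $\mathbb Z^3$, the numbers $G(x,\{y\})$ are bounded, but $\lambda_0=0$.
\end{exa}

\begin{exa}[The maximum principle cannot be dropped]
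Let $G(i,\{k\})=(ik)^{-1/2}$ on $\{1,2,\dots\}$. Then $\tau(A,B)\le2(\max B/\max A)^{1/2}$, so $\kappa\le2$. However, $G^2(1,\{1\})=\infty$, and so $\lambda_0=0$.
\end{exa}

\begin{exa}[Cycles of bounded length do not suffice]
Consider the chain on $\{1,2,\dots\}$ which, from $i$, jumps to $i+1$ at rate $1$, jumps to $1$ at rate $p_i=e^{-\sqrt i}$ (if $i\ge2$), and is killed at rate $i^{-1/4}$. We claim that $\lambda_0=0$, although for each $m$ the means $M$ of the cycles of length at most $m$ are bounded.

Let $\sigma$ be the return time to $1$. If $0<\lambda<\lambda_0$, then $\EE_1[e^{\lambda\sigma};\sigma<\zeta]<1$ by the renewal equation, and $\lambda$ is smaller than all the total rates $q_i$. The loop $1\to2\to\cdots\to n\to1$ alone contributes $p_n\prod_{i\le n}(q_i-\lambda)^{-1}$ to this expectation. This tends to infinity, because $q_i\to1$ and $p_n^{1/n}\to1$. Hence $\lambda_0=0$.

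Next, $G(x,[1,a])\le a^{1/4}$ for all $x$, since the killing rate on $[1,a]$ is at least $a^{-1/4}$. Starting from $a$, the probability of ever jumping to $1$ is at most $\sum_{i\ge a}p_i$. With $\eta_a=a^{1/4}\sum_{i\ge a}p_i$, we thus have
$$G(a,[1,a-1])\le\eta_a,\qquad G(a,[1,a])\le1+\eta_a.$$
Put $c=1+\sup_a\eta_a\exp(ma^{1/4})<\infty$. Take a cycle of length at most $m$, and let $a$ be the largest point in its sets. If $a$ belongs to all of them, then all $\tau_i\le c$. Otherwise, $a\in A_i\setminus A_{i+1}$ for some $i$. Then $\tau_i\le\eta_a$, while the other $\tau_k$ are at most $a^{1/4}$. This gives $\prod_kF(\tau_k/c)\le c^{-1}\eta_a\exp(ma^{1/4})\le1$. In both cases $M\le c$.
\end{exa}

\section{The ergodic case}

Let $X$ be an irreducible, non-explosive and positive recurrent chain on a countable set $E$ with at least two points. Denote its stationary distribution by $\pi$, and the hitting time of $y$ by $T_y$. Fix a state $o$. For finite nonempty $A$ and $B$, define
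$$\tau(A,B)=\frac{\pi(B)}{\pi_o}+\min_{x\in A}\EE_x\int_0^{T_o}\one_B(X_t)\,\dd t.$$
The last expectation equals $\sum_{y\in B}\pi_y(\EE_xT_o+\EE_oT_y-\EE_xT_y)$, by the occupation time identity (cf.\ \cite[Chapter 2]{AF}). So the next criterion is expressed by $\pi$ and mean hitting times alone.

\begin{thm}[Criterion for exponential ergodicity]\label{erg}
The chain is exponentially ergodic iff
$$\sup_{m\ge1}\ \sup_{A_1,\dots,A_m}\big[\tau(A_1,A_2)\cdots\tau(A_m,A_1)\big]^{1/m}<\infty,$$
where the $A_i$ are finite nonempty sets.
\end{thm}

\begin{proof}
Let $\widetilde X$ be $X$ killed at rate $1$ while it is at $o$, and let $q_o$ be the jump rate of $X$ at $o$. Started from $o$, the chain $\widetilde X$ spends mean time $1$ at $o$ and makes on average $q_o$ excursions. Each excursion spends mean time $\pi_y/(\pi_oq_o)$ at $y\ne o$. Therefore the Green operator of $\widetilde X$ produces the quantity $\tau$ above. By Theorem \ref{main}, the stated condition means that $\widetilde X$ has $\lambda_0>0$.

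Let $\sigma$ be the first return time of $X$ to $o$ after leaving it. For $0\le\lambda<q_o$, the renewal equation gives
$$\int_0^\infty e^{\lambda t}\,\widetilde p_t(o,o)\,\dd t=\frac1{q_o+1-\lambda}\sum_{k\ge0}r(\lambda)^k,\qquad
r(\lambda)=\frac{q_o-\lambda}{q_o+1-\lambda}\,\EE_oe^{\lambda\sigma}.$$
Since $r(0)<1$, dominated convergence shows that $\lambda_0>0$ iff $\EE_oe^{\lambda\sigma}<\infty$ for some $\lambda>0$. The latter is equivalent to exponential ergodicity \cite[Theorem 4.44]{C04}.
\end{proof}

For monotone chains, the sets can be eliminated. Consider an irreducible chain on $\{1,2,\dots\}$ with lifetime $\zeta$, whose Green operator preserves nondecreasing functions. The jumps may be unbounded in both directions. Define
$$K(a,b)=G\big(a,[b,\infty)\big),\qquad\lambda_*=\sup\{\lambda\ge0:\EE_1e^{\lambda\zeta}<\infty\}.$$
The typical example is a stochastically monotone ergodic chain on $\{0,1,\dots\}$, killed on hitting $0$. By \cite{LMT}, the original chain then converges in total variation at every exponential rate smaller than $\lambda_*$.

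\begin{thm}[Explicit estimates for monotone chains]\label{mon}
Set
$$\begin{aligned}
\delta_*&=\sup_{m\ge1}\ \sup_{a_1,\dots,a_m}M\big(K(a_1,a_2),\dots,K(a_m,a_1)\big),\\
\kappa_*&=\sup_{m\ge0}\ \sup_{a_0<\dots<a_m}\Big[K(a_0,a_m)\prod_{i=1}^mK(a_i,a_{i-1})\Big]^{1/(m+1)}.
\end{aligned}$$
Then $(4\delta_*)^{-1}\le\lambda_*\le\delta_*^{-1}$ and $(12\kappa_*)^{-1}\le\lambda_*\le\kappa_*^{-1}$.
\end{thm}

\begin{proof}
(a) Let $0<\lambda<\lambda_*$. By irreducibility, $f(x)=\EE_xe^{\lambda\zeta}$ is finite everywhere. By monotonicity, $\tau([a,\infty),[b,\infty))=K(a,b)$. As noted in the proof of Theorem \ref{mom}, \eqref{step} holds for $f$ and these half-lines. Multiplying along a cycle, we obtain $\kappa_*\le\delta_*\le\lambda_*^{-1}$.

(b) Let $\delta_*<\infty$. For a path $\{1\}=A_0,\dots,A_m=E$, put $a_i=\min A_i$. Then $a_0=a_m=1$ and $\tau(A_{i-1},A_i)\le K(a_{i-1},a_i)$. Hence $W_{1/\delta_*}(1)\le1$, and Theorem \ref{mom} gives $\lambda_*\ge(4\delta_*)^{-1}$.

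(c) Let $\kappa_*<\infty$, and scale so that $\kappa_*=1$. Define $a_0=1$ and $a_{k+1}=\inf\{x:K(x,a_k)>4\}$, stopping if this is infinite. Since $K(x,a_k)\le K(a_k,a_k)\le1$ for $x\le a_k$, the sequence is strictly increasing. So the sets $S_k=[a_k,a_{k+1})$ partition the space. On $S_k$ we have $G\one_{S_k}\le K(\cdot,a_k)\le4$, and by (H1) the same bound $4$ holds everywhere. For $x\in S_l$ and $k>l$, the definition of $\kappa_*$, applied to $a_{l+1}<\dots<a_k$, gives
$$G(x,S_k)\le K(a_{l+1},a_k)\le4^{-(k-l-1)}.$$
Let $f=2^k$ on $S_k$. For $x\in S_l$,
$$Gf(x)\le4\sum_{k\le l}2^k+\sum_{k>l}2^k4^{-(k-l-1)}\le12f(x).$$
Thus $G^m1\le12^mf$, and Kac's formula yields $\lambda_*\ge1/12$.
\end{proof}

Finally, we point out that Theorem \ref{erg} decides whether the rate of convergence is positive, but does not estimate it. For a non-reversible chain this rate also depends on nearly periodic behavior, which is not studied here.

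\end{document}
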